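\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\one}{\boldsymbol{1}}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
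\newtheorem{assumption}[thm]{Assumption}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{Regularity thresholds for optimal semiclassical spectral asymptotics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how regular the coefficients of an elliptic operator must be for its Riesz mean of order $\gamma\in[0,1]$ to have the optimal remainder $O(\hbar^{1+\gamma-d})$. At a non-critical energy we show that $C^{1,\mu}$ coefficients suffice if $\mu>\gamma/2$, and in general do not if $\mu<\gamma/2$. For Lipschitz coefficients we prove a remainder estimate without any non-critical condition. It gives the optimal Weyl law for Lipschitz metrics on closed manifolds and for Schr\"odinger operators with Lipschitz potentials in dimension $d\geq3$. For $d=3$ no weaker modulus of continuity is sufficient.
\end{abstract}

\tableofcontents

\section{Introduction}
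Let $A(\hbar)$ be a self-adjoint operator in $L^2(\R^d)$ associated with an elliptic form
\begin{equation}\label{form}
\cA_\hbar[u,v]=\sum_{|\alpha|,|\beta|\leq m}\int a_{\alpha\beta}(x)\,(\hbar D)^\beta u\;\overline{(\hbar D)^\alpha v}\,dx .
\end{equation}
Put $g_0=\one_{(-\infty,0]}$ and $g_\gamma(t)=\max(0,-t)^\gamma$ for $0<\gamma\leq1$. Our subject is the behaviour of $\Tr g_\gamma(A(\hbar))$ as $\hbar\to0$. It is governed by the real symbols
\[
a_0=\sum_{\alpha,\beta}a_{\alpha\beta}\,p^{\alpha+\beta},\qquad
a_1=i\sum_{\alpha,\beta,j}\frac{\beta_j-\alpha_j}{2}\,\partial_{x_j}a_{\alpha\beta}\;p^{\alpha+\beta-e_j}.
\]
For smooth coefficients Helffer and Robert \cite{HR1,HR2} obtained the optimal remainder $O(\hbar^{1+\gamma-d})$ under the non-critical condition
\begin{equation}\label{nc}
\nabla_{x,p}\,a_0\neq0\quad\text{on } a_0^{-1}(\{0\}).
\end{equation}
Mikkelsen \cite{Mi1} states this remainder for $C^{1,\mu}$ coefficients if $\gamma=0$, for $C^2$ coefficients if $0<\gamma<1$ and for $C^{2,\mu}$ coefficients if $\gamma=1$. He assumes that $\{a_0\leq0\}$ is compact and that
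\begin{equation}\label{ncp}
\nabla_p\,a_0\neq0\quad\text{on } a_0^{-1}(\{0\}).
\end{equation}
Condition \eqref{ncp} is natural locally and on closed manifolds. On $\R^d$, however, these two hypotheses force $\{a_0\leq0\}$ to be empty. Indeed, if $(x^0,p^0)$ maximises $x_1$ on this set, then $a_0(x^0,\cdot)\geq0$ by continuity, so $a_0$ and $\nabla_pa_0$ both vanish at $(x^0,p^0)$. A global theorem therefore has to deal with turning points. This leads to two questions:
\begin{enumerate}
\item How much regularity is needed under \eqref{nc}?
\item What holds for Lipschitz coefficients, under \eqref{ncp} or with no such condition?
\end{enumerate}

\subsection{Assumptions and main results I}
We write $\cC^s$ for the bounded functions in $C^{0,s}$ if $0<s\leq1$, and for the bounded functions with gradient in $\cC^{s-1}$ if $1<s\leq2$. Thus $\cC^1$ is the Lipschitz class. Also, $\cC^0$ denotes the bounded continuous functions and $\|u\|_{H^m_\hbar}=\|\langle\hbar D\rangle^mu\|$.

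\begin{assumption}\label{as1}
Let $1\leq s\leq2$, $m\geq1$ and let $\Omega\subset\R^d$ be open. The coefficients $a_{\alpha\beta}=\overline{a_{\beta\alpha}}$ are locally in $\cC^s$ on $\Omega$, and $\sum_{|\alpha|=|\beta|=m}a_{\alpha\beta}(x)p^{\alpha+\beta}>0$ for $x\in\Omega$, $p\neq0$. For small $\hbar$, the operator $A(\hbar)\geq1-C_0$ is self-adjoint, with closed form $\cA_\hbar$ and form domain $\cD\supset C_0^\infty(\Omega)$. With $\Lambda=(A(\hbar)+C_0)^{1/2}$ we suppose that
\begin{enumerate}[label=(\roman*)]
\item $\|\varphi v\|_{H^m_\hbar}\leq C_\varphi\|\Lambda v\|$ for $\varphi\in C_0^\infty(\Omega)$ and $v\in\cD$;
\item \eqref{form} holds for $u\in C_0^\infty(\Omega)$ and $v\in\cD$.
\end{enumerate}
\end{assumption}

\begin{assumption}\label{as2}
There are a compact set $\cK\subset\Omega$ and $\nu>0$ such that $a_0\geq\nu$ on $(\Omega\setminus\cK)\times\R^d$, and $\cA_\hbar[u,u]\geq\nu\|u\|^2$ for all $u\in\cD$ vanishing on $\cK$.
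\end{assumption}

By G{\aa}rding's inequality, both assumptions hold for Friedrichs extensions of uniformly elliptic forms with bounded, uniformly continuous coefficients that are $\cC^s$ near $\cK$ and satisfy $a_0\geq2\nu$ for $x\notin\cK$. They also hold for $-\hbar^2\Delta+V$ if $V\in L^1_{\rm loc}$ is $\cC^s$ near $\cK$ and $V\geq\nu$ outside $\cK$.

\begin{thm}\label{main1}
Let $\gamma\in[0,1]$ and $\gamma/2<\mu\leq1$. Suppose that Assumption~\ref{as1} with $s=1+\mu$, Assumption~\ref{as2} and \eqref{nc} hold. Then for small $\hbar$
\[
\Big|\Tr g_\gamma(A(\hbar))-\frac1{(2\pi\hbar)^d}\int_{\{a_0\leq0\}}\big(|a_0|^\gamma-\hbar\gamma\,a_1|a_0|^{\gamma-1}\big)\,dx\,dp\Big|\leq C\hbar^{1+\gamma-d}.
\]
\end{thm}

The sign of the second term, which differs from the one printed in \cite{Mi1}, is that of $g_\gamma'$. The number $\gamma/2$ is the true threshold.

\begin{thm}\label{sharp1}
The estimate of Theorem~\ref{main1} fails for some operators that satisfy all its hypotheses other than the regularity:
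\begin{enumerate}[label=(\alph*)]
\item for $(\hbar^2\Delta+1)^2+V$ with $V\in C^{1,\mu}$, whenever $d\geq1$ and $0<\mu<\gamma/2$;
\item for $-\hbar^2\Delta+V$ with $V\in C^1$, when $d=1$ and $\gamma=0$.
\end{enumerate}
\end{thm}

\subsection{Assumptions and main results II}
For real $\psi$ define
\[
\cR_\gamma(\psi)=\Tr[\psi\,g_\gamma(A(\hbar))\psi]-\frac1{(2\pi\hbar)^d}\int_{\Omega\times\R^d}\psi^2\big(g_\gamma(a_0)-\hbar\gamma\,a_1|a_0|^{\gamma-1}\one_{\{a_0<-\hbar\}}\big)\,dx\,dp .
\]
The restriction to $a_0<-\hbar$ keeps the integral finite at critical levels. Under \eqref{nc}, removing it changes $\cR_\gamma$ by $O(\hbar^{1+\gamma-d})$.

\begin{thm}\label{main2}
Let $\gamma\in[0,1]$ and let Assumption~\ref{as1} hold with $s=1$. Suppose either that $\psi=1$ and Assumption~\ref{as2} holds, or that $\psi\in C_0^\infty(\Omega)$ and $\Tr g_0(A(\hbar))=O(\hbar^{-d})$. Let $\cN\subset\Omega\times\R^d$ be a compact neighbourhood of $\{a_0=0,\ x\in\supp\psi\}$. Then for small $\hbar$
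\[
|\cR_\gamma(\psi)|\leq C\hbar^{-d}\Big(\hbar^2+\int_{\cN}\frac{\eta^2\,dx\,dp}{(|a_0|+\eta)^{2-\gamma}}\Big),\qquad \eta=\frac{\hbar}{|\nabla_pa_0|+\hbar^{1/3}}.
\]
\end{thm}

\begin{corollary}\label{cor1}
(a) In Theorem~\ref{main2}, suppose that \eqref{ncp} holds over $\supp\psi$. Then $\cR_\gamma(\psi)=O(\hbar^{1+\gamma-d})$ for all $\gamma<1$. The same is true for $\gamma=1$ if Assumption~\ref{as1} holds with some $s>1$.

(b) Let $\mathsf g$ be a Lipschitz metric and $\varrho>0$ a Lipschitz function on a closed $d$-manifold. The number of eigenvalues $\lambda_k^2\leq\lambda^2$ of $-\Delta_{\mathsf g}u=\lambda_k^2\varrho u$ equals
\[
(2\pi)^{-d}\Vol(\{p\in\R^d:|p|\leq1\})\,\lambda^d\int\varrho^{d/2}\,d{\rm vol}_{\mathsf g}+O(\lambda^{d-1}).
\]
\end{corollary}

\begin{corollary}\label{cor2}
In Theorem~\ref{main2}, let $m=1$ and let the coefficients be real. This allows a Lipschitz metric, vector potential and scalar potential. Then
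\[
\cR_\gamma(\psi)=O(\hbar^{\kappa-d}),\qquad\kappa=\min\Big(1+\gamma,\frac{d+2\gamma}3\Big),
\]
with an extra factor $|\log\hbar|$ if $\gamma=1$ and $d\geq4$. In particular $\cR_0(\psi)=O(\hbar^{1-d})$ for $d\geq3$.
\end{corollary}

\begin{thm}\label{sharp2}
Let $\omega$ be a concave modulus of continuity with $\omega(t)/t\to\infty$ as $t\to0$.
\begin{enumerate}[label=(\alph*)]
\item Corollary~\ref{cor1}(b) fails on the circle for some $\varrho$ with modulus of continuity $O(\omega)$.
\item For $d=3$ there is a potential $V$ with modulus of continuity $O(\omega)$, equal to $1$ near infinity, such that $\cR_0(1)\neq O(\hbar^{-2})$ for $-\hbar^2\Delta+V$.
\item If $d\leq3+\gamma$, the exponent $\kappa$ in Corollary~\ref{cor2} cannot be increased, even for $-\hbar^2\Delta+V$.
\end{enumerate}
\end{thm}

\begin{remark}
We do not decide the borderline case $\mu=\gamma/2>0$ of Theorem~\ref{main1}, nor whether the logarithm in Corollary~\ref{cor2} is needed. We also leave open whether some H\"older exponent below one suffices in Corollary~\ref{cor1}(b) for $d\geq2$, or in Corollary~\ref{cor2} for $d\geq4$. The perturbations by admissible operators considered in \cite{Mi1} are not treated.
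\end{remark}

\subsection{Previous work}
Under \eqref{ncp}, optimal Weyl laws were proved by Zielinski for $C^{1,1}$ coefficients (see \cite{Zi2}) and by Ivrii \cite{Iv1} for $C^{1,\mu}$ coefficients. Bronstein and Ivrii \cite{BI} lowered this to first derivatives with modulus of continuity $|\log t|^{-1}$, which is the weakest hypothesis we know of. These proofs smooth the coefficients at a scale at least $\hbar|\log\hbar|$, and so lose a logarithm or more in the Lipschitz case. For Lipschitz metrics, Smith's spectral cluster estimate \cite{Sm} gives the upper bound $O(\lambda^{d-1})$ for the number of $\lambda_k$ in a unit interval, but not the asymptotics.

Ivrii \cite{Iv2,Iv3} removes \eqref{ncp} by rescaling, under conditions on the Hessian of $a_0$ and with more than Lipschitz regularity. For general order and \eqref{nc} alone, the results known to us need about two derivatives; Zielinski \cite{Zi3} uses $C^{2,\mu}$. For Schr\"odinger operators, Mikkelsen \cite{Mi2} proves the optimal Weyl law for $d\geq3$ and $V\in C^{1,1/2}$, and optimal Riesz means for $d\geq4$ and $V$ at least $C^2$. He expects the optimal Weyl law for Lipschitz $V$, and notes that he knows no counterexample at any regularity. Corollary~\ref{cor2} confirms this expectation and Theorem~\ref{sharp2} gives counterexamples.

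We use neither framing operators nor a propagator. Instead we prove an expansion of resolvent traces with error $O(\hbar^2)$ for Lipschitz symbols, and compare the operator with a dissipative model so that the localisation error enters quadratically. Several tools are borrowed. The almost analytic deformation follows Dimassi and Sj\"ostrand \cite[Chapter 12]{DS}. The differential inequality is Mourre's \cite{Mo}, with the mollification familiar from \cite{ABG}. The Tauberian step is a form of Pleijel's \cite{Pl}. The phase space decomposition is in the tradition of Ivrii \cite{Iv3} and Fefferman and Phong \cite{FP}, and the counting of boxes by polynomial approximation is in that of Yomdin \cite{Yo}.

\section{Preliminaries and notation}
We write $\zeta=(x,p)$, and $B_k$ is the open ball of radius $k$ about $0$ in $\R^{2d}$. The relation $\chi\prec\chi'$ means that $\chi'=1$ near $\supp\chi$. We denote Weyl quantisation with parameter $h$ by $\Op$ or $\Op_h$; $h$ always stays bounded. Traces are normalised by
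\[
\tr=(2\pi h)^d\Tr,\qquad\|T\|_1=\tr|T|,\qquad\|T\|_2^2=\tr T^*T.
\]
We fix an even mollifier $0\leq\phi\in C_0^\infty(\{|x|<1\})$ with integral one and put $\phi_\xi=\xi^{-d}\phi(\cdot/\xi)$. Convolutions are taken in $x$.

We use the standard calculus for smooth symbols \cite{DS,Zw}. In particular, $\|\Op(b)\|_1\lesssim1$ for Schwartz symbols, $\tr(\Op(b)\Op(c))=\int bc$, and $\Op(b)^2-\Op(b^2)=h^2\Op(c)$ with $c$ bounded in the Schwartz space. We also use the following consequence of the Helffer--Sj\"ostrand formula. If the Stieltjes transform of a finite signed measure $\mathfrak m$ is $O(\delta|\im z|^{-n})$ on bounded sets, then $\int f\,d\mathfrak m=O(\delta)$ for $f\in C_0^\infty(\R)$.

\begin{prop}[{\cite[Theorem 1.4.10]{Ho}}]\label{part}
Let $\ell,r>0$ be functions on $\R^{2d}$. Suppose that $|x'-x|\leq c\ell(\zeta)$ and $|p'-p|\leq cr(\zeta)$ imply that $\ell(\zeta')/\ell(\zeta)$ and $r(\zeta')/r(\zeta)$ lie in $[C^{-1},C]$. For small $c_*>0$ there are points $\zeta_k$ and real functions $\chi_k$ with $\sum\chi_k^2=1$ and the following properties. Put
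\[
\ell_k=c_*\ell(\zeta_k),\qquad r_k=c_*r(\zeta_k),\qquad\Phi_k(x,p)=\zeta_k+(\ell_kx,r_kp).
\]
Then the sets $\Phi_k(B_5)$ have bounded overlap and the functions $\chi_k\circ\Phi_k$ are bounded in $C_0^\infty(B_1)$. The bounds depend only on $c,C,c_*,d$.
\end{prop}

\section{Definitions and properties of rough pseudo-differential operators}
\begin{definition}
For $0\leq s\leq2$, let $\cW^s$ be the algebra of symbols $a=a_\infty(x)+\int\hat a(x,u)e^{iu\cdot p}\,du$ with
\[
|a|_s=\|a_\infty\|_{\cC^s}+\int\langle u\rangle^2\|\hat a(\cdot,u)\|_{\cC^s}\,du<\infty .
\]
Let $\cS^s$ be the space of symbols that are constant outside $B_6$, normed by $\|a\|_{\cS^s}=\max_{|\alpha|\leq d+3}\sup_p\|\partial_p^\alpha a(\cdot,p)\|_{\cC^s}$.
\end{definition}
We have $|a|_s\lesssim\|a\|_{\cS^s}$. In formulas we treat $a_\infty$ as a point mass of $\hat a$ at $u=0$.

\begin{lemma}\label{calc}
\begin{enumerate}[label=(\roman*)]
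\item $\|\Op(a)\|\leq|a|_0$, and $\|\Op(a)\Op(b)-\Op(ab)\|\lesssim h^s|a|_s|b|_s$ for $0<s\leq1$.
\item Let $1\leq s\leq2$. If $a,b$ have disjoint supports, then $\|\Op(a)\Op(b)\|\lesssim h^s|a|_s|b|_s$. If $\chi_1,\chi_2,\chi\in\cW^s$ and $\chi_2\prec\chi\prec1-\chi_1$, then $\|\Op(\chi_1)\Op(a)\Op(\chi_2)\|\lesssim h^s|a|_s$.
\item If $a\geq c>0$ and $a$ is bounded in $\cS^s$ for some $s>0$, then $\Op(a)\geq c/4$ for small $h$.
\item If $j\in C_0^\infty(B_2)$ and $a$ is polynomially bounded and vanishes on $B_3$, then $\Op(j)\Op(a)\Op(j)=O(h^\infty)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The operator $\Op(c(x)e^{iu\cdot p})$ maps $f$ to $c(x+hu/2)f(x+hu)$. This gives the norm bound. It also shows that $\Op(a)\Op(b)$ has the symbol
\begin{equation}\label{moyal}
a\#b=\iint\hat a(x-\tfrac h2u_2,u_1)\,\hat b(x+\tfrac h2u_1,u_2)\,e^{i(u_1+u_2)\cdot p}\,du_1du_2 .
\end{equation}
Expansion in $h$ gives (i). For $s>1$ it gives $a\#b=ab+\frac h{2i}\{a,b\}$ up to a symbol whose quantisation is $O(h^s|a|_s|b|_s)$. This proves the first part of (ii), and the second follows on writing $a=\chi a+(1-\chi)a$. For (iii), apply (i) to the square of $\Op((a-c/2)^{1/2})$.

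For (iv) we use the formula $\Op(a)=(\pi h)^{-d}\int a(\zeta)\Pi_\zeta\,d\zeta$, where $\Pi_\zeta f(y)=e^{2i(y-x)\cdot p/h}f(2x-y)$ is the reflection in $\zeta$ \cite{Ro}. We have $\Op(j)\Pi_\zeta\Op(j)=\Op(j)\Op(j(2\zeta-\cdot))\Pi_\zeta$. For $|\zeta|\geq3$ the two supports are at distance at least $2|\zeta|/3$, so this operator is $O(h^N|\zeta|^{-N})$ for all $N$.
\end{proof}

When $a$ and $\Op(a)$ are invertible, put
\[
F(a,b)=\tr\big(\Op(b)\Op(a)^{-1}\big)-\int b/a\;d\zeta .
\]

\begin{prop}\label{trace}
There is $n_0\geq3$, depending only on $d$, with the following property. Let $a$ be bounded in $\cS^1$ and $b$ bounded in $C_0^\infty(B_1)$. Suppose that $|a|\geq\delta$ and $\|\Op(a)^{-1}\|\leq1/\delta$, where $0<\delta\leq1$. Then
\[
|F(a,b)|\lesssim h^2\delta^{-n_0},\qquad|d_aF(a,b)[\dot a]|\lesssim h^2\delta^{-n_0}\|\dot a\|_{\cS^1}.
\]
\end{prop}
\begin{proof}
Put $q=1/a$, $Q=\Op(q)$ and $T=\Op(a)$. Then $|q|_1\lesssim\delta^{-d-5}$ and
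\[
T^{-1}=2Q-QTQ+(1-QT)T^{-1}(1-TQ).
\]
The last term is $O(h^2|q|_1^2/\delta)$ by Lemma~\ref{calc}(i). So it suffices to show that $I(h)=\int b\,(q\#a\#q)\,d\zeta$ equals $I(0)+O(h^2|q|_1^2)$.

By \eqref{moyal}, $I(h)$ is the integral of $b\,e^{i(u_1+u_2+u_3)\cdot p}$ against
\[
\hat q\big(x-\tfrac h2(u_2+u_3),u_1\big)\,\hat a\big(x+\tfrac h2(u_1-u_3),u_2\big)\,\hat q\big(x+\tfrac h2(u_1+u_2),u_3\big).
\]
Exchanging $u_1$ and $u_3$ shows that $I$ is even. For $f_i\in\cC^1$, the function $(y_1,y_2,y_3)\mapsto\int b(x,p)\prod_if_i(x+y_i)\,dx$ has second derivatives $O(\prod\|f_i\|_{\cC^1})$: if both derivatives fall on one factor, integrate by parts once. Hence $2(I(h)-I(0))=I(h)+I(-h)-2I(0)=O(h^2|q|_1^2)$.

Finally, $F$ is holomorphic in $a$, and the hypotheses persist with $\delta/2$ on an $\cS^1$-ball of radius $c\delta$. Cauchy's estimate gives the second bound, after increasing $n_0$.
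\end{proof}

\section{The resolvent of a rough operator}
\begin{definition}\label{local}
Let $1\leq s\leq2$, $0<\eps\leq1$ and $\delta_N=\eps h^s+h^N$. A \emph{local operator} is a bounded self-adjoint operator $H=\Op(\sigma)+E$, where $\sigma=\sigma^\sharp+w$ with $\sigma^\sharp,w$ real, such that:
\begin{enumerate}[label=(\roman*)]
\item for some $M$ and all $\alpha$, $|\partial^\alpha\sigma^\sharp|\lesssim\langle\zeta\rangle^{M+1}$ and $|\partial_p^\alpha w|_s\lesssim\eps$;
\item for $j\in C_0^\infty(B_3)$, Schwartz symbols $c$ and all $N$,
\[
\|E\Op(j)\|\lesssim\delta_N,\qquad\|\Op(j)E\Op(j)\|\lesssim\delta_N^2,\qquad\|E\Op(c)\|_1\lesssim1 .
\]
\end{enumerate}
We call $H$ \emph{elliptic} if $|\sigma|\geq c$ on $B_4$. We call it \emph{$p$-monotone} if $\partial_e\sigma\geq c$ on $B_4$ for a unit vector $e\in\{0\}\times\R^d$. We call it \emph{$x$-monotone} if $s>1$ and $\partial_e\sigma,\partial_e\sigma^\sharp\geq c$ on $B_4$ for a unit vector $e\in\R^d\times\{0\}$.
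\end{definition}
The constants below depend on those in this definition, but not on $h$, $\eps$ or $\|H\|$. For real $b$ in a bounded subset of $C_0^\infty(B_1)$ we study
\[
D_b(z)=\tr\big(\Op(b)(H-z)^{-1}\big)-\int\frac{b}{\sigma-z}\,d\zeta .
\]

\subsection{Comparison with a dissipative model}
Fix a real $\theta\in C_0^\infty(B_5)$ equal to $1$ on $B_4$. Let $\Gamma$ be the square of a smooth real function, with $\Gamma=0$ on $B_3$ and $\Gamma=1$ outside $B_4$. Put
\[
a=\theta\sigma-i\Gamma,\qquad H_0=\Op(a),\qquad R_0=(H_0-z)^{-1},\qquad R=(H-z)^{-1}.
\]
Since $\Op(\Gamma)\geq-Ch^2$, we have $\|R_0\|\leq2/\im z$ when $\im z\geq h$ and $h$ is small. Fix a real $j_1\in C_0^\infty(B_2)$ equal to $1$ near $\overline{B_1}$. Put $J_1=\Op(j_1)$ and $Y=1+\|R_0J_1\|_2+\|J_1R_0\|_2$.

\begin{lemma}\label{compare}
For small $h$, bounded $z$ with $y=\im z\geq h$, and every $N\geq1$,
\[
|D_b(z)-F(a-z,b)|\lesssim Y^2y^{-1}\big(\eps h^s+h(h/y)^N\big)^2 .
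\]
\end{lemma}
\begin{proof}
Choose real $j_1\prec j_2\prec\dots\prec j_{N+2}$ in $C_0^\infty(B_2)$. Put $J_k=\Op(j_k)$, $K_k=[H_0,J_k]$, $J=J_{N+2}$, $K_0=[H_0,J]$ and $V=H-H_0$. Write $\delta=\eps h^s+h(h/y)^N$. Lemma~\ref{calc} and Definition~\ref{local} give
\begin{equation}\label{VJ}
\|VJ\|+\|JV\|+\|K_{k+1}J_k\|\lesssim\delta,\qquad\|JVJ\|\lesssim\delta^2,\qquad\|K_k\|\lesssim h .
\end{equation}
Let $Z_k=\|K_kR_0J_1\|_2$, so that $Z_2\lesssim hY$. We have $(1-J_k)R_0J_1=R_0(1-J_k)J_1-R_0K_kR_0J_1$. Inserting $1=J_k+(1-J_k)$ after $K_{k+1}$ gives, for $k\geq2$,
\[
Z_{k+1}\lesssim\delta Y+(h/y)(Z_k+h^{N+1}).
\]
Hence $\|K_0R_0J_1\|_2\lesssim\delta Y$. In the same way $\|J_1R_0K_0\|_2\lesssim\delta Y$.

Let $K=HJ-JH_0=VJ+K_0$ and $K'=JH-H_0J=JV-K_0$. Then $RJ=JR_0-RKR_0$ and $JR=R_0J-R_0K'R$, so
\[
JRJ=J^2R_0-R_0JKR_0+R_0K'RKR_0 .
\]
Subtracting the same identity with $H_0$ in place of $H$, we obtain
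\[
J(R-R_0)J=R_0\big(-JVJ+K'RK+K_0R_0K_0\big)R_0 .
\]
Thus $\|J_1J(R-R_0)JJ_1\|_1\lesssim\delta^2Y^2/y$. Since $\Op(b)=JJ_1\Op(b)J_1J+O(h^\infty)$ in trace norm and $a=\sigma$ on $B_1$, the lemma follows.
\end{proof}

\subsection{Estimates for the model}
\begin{lemma}\label{model}
Let $h$ be small, $2h\leq y\leq1$ and $f(z)=F(a-z,b)$. If $H$ is of one of the three types, then $Y^2\lesssim1/y$ for $|z-iy|\leq y/2$. Moreover,
\[
y^n|f^{(n)}(iy)|\lesssim
\begin{cases}
h^2y^n&\text{if $H$ is elliptic or $p$-monotone, }n\geq0,\\
\min\{y^n+\eps,\ h^2(y^n+\eps y^{-n_0})\}&\text{if $H$ is $x$-monotone, }n\geq1.
\end{cases}
\]
\end{lemma}
\begin{proof}
In the elliptic case $|a|\geq c$, and $\Op(1/a)$ inverts $H_0$ up to $O(h)$. So $R_0$ is bounded for $z$ in a fixed neighbourhood of $[2ih,i]$. Proposition~\ref{trace} and Cauchy's estimate give the claim.

\emph{Deformation.} Now let $H$ be monotone in the direction $e$. Put $\mathsf D=\partial_\xi+i\partial_e$ and fix a large $N$. For a symbol $c$ that is smooth along $e$, set $c_\xi=\sum_{k\leq N}(-i\xi\partial_e)^kc/k!$. Then $\mathsf Dc_\xi=O(\xi^N)$. This defines $b_\xi$. It also defines $a_\xi$ in the \emph{smooth case}, by which we mean that $H$ is $p$-monotone or $w=0$. There $\|\mathsf Da_\xi\|_{\cS^1}\lesssim\xi^N$. Otherwise put $a^\sharp=\theta\sigma^\sharp-i\Gamma$ and
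\[
a_\xi=(a^\sharp)_\xi+(1-i\xi\partial_e)\big((\theta w)*\phi_\xi\big),\qquad\text{so that}\quad|\mathsf Da_\xi|_0\lesssim\xi^N+\eps\xi^{s-1}.
\]
In both cases $|a_\xi-a+i\xi\partial_ea|_0=o(\xi)$ uniformly, so $-\im a_\xi=\Gamma+\xi\partial_e(\theta\sigma)+o(\xi)$. For large $C$ we have $\partial_e(\theta\sigma)+C\Gamma\geq c$ everywhere. Lemma~\ref{calc}(iii) therefore gives a fixed $\xi_0>0$ such that
\begin{equation}\label{pos}
-\im(\Op(a_\xi)-z)\gtrsim\xi+y,\qquad-\im(a_\xi-z)\gtrsim\xi+y
\end{equation}
for $0\leq\xi\leq\xi_0$ and $z$ in the disc $\Delta_\xi=\{|z-iy|\leq c(\xi+y)\}$.

\emph{Hilbert--Schmidt bound.} Let $R_\xi=(\Op(a_\xi)-z)^{-1}$ and $\Psi(\xi)=\tr(J_1R_\xi J_1)$. By \eqref{pos},
\[
\|R_\xi J_1\|_2^2+\|J_1R_\xi\|_2^2\lesssim|\Psi|/(\xi+y).
\]
The trace is unchanged when all symbols are translated along $e$. Hence, with $J_1'=\Op(\partial_ej_1)$,
\[
\Psi'=i\tr(J_1'R_\xi J_1+J_1R_\xi J_1')-\tr\big(J_1R_\xi\Op(\mathsf Da_\xi)R_\xi J_1\big).
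\]
It follows that $|\Psi'|\lesssim\xi^{-1/2}|\Psi|^{1/2}+\xi^{\mu_0-1}|\Psi|$ for some $\mu_0>0$. As $|\Psi(\xi_0)|\lesssim1$, Gronwall's inequality shows that $\Psi$ is bounded. Thus
\begin{equation}\label{HS}
\|R_\xi J_1\|_2^2+\|J_1R_\xi\|_2^2+\int_{B_1}|a_\xi-z|^{-2}d\zeta\lesssim(\xi+y)^{-1}.
\end{equation}
For the integral we used monotonicity and $|a_\xi-z|\gtrsim|\sigma|+\xi+y$ on $B_1$. Taking $\xi=0$ and using the resolvent identity gives the bound on $Y$.

\emph{Derivatives.} Let $f_\xi(z)=F(a_\xi-z,b_\xi)$. Translation invariance gives
\[
\partial_\xi f_\xi=F(a_\xi-z,\mathsf Db_\xi)+d_aF(a_\xi-z,b_\xi)[\mathsf Da_\xi].
\]
In the smooth case, Proposition~\ref{trace} bounds this by $h^2\xi^N(\xi+y)^{-n_0}$ on $\Delta_\xi$, and bounds $f_{\xi_0}$ by $h^2$ on $\Delta_{\xi_0}$. Take $N\geq n+n_0$, apply Cauchy's estimate on $\Delta_\xi$ and integrate in $\xi$. This gives $|f^{(n)}(iy)|\lesssim h^2$.

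In the remaining case we write out the derivative,
\[
d_aF(a_\xi-z,b_\xi)[\dot a]=-\tr\big(\Op(b_\xi)R_\xi\Op(\dot a)R_\xi\big)+\int b_\xi\dot a\,(a_\xi-z)^{-2}d\zeta,
\]
and use $\Op(b_\xi)=J_1\Op(b_\xi)J_1+O(h^\infty)$. By \eqref{HS}, $|\partial_\xi f_\xi|\lesssim(\xi^N+\eps)/(\xi+y)$ on $\Delta_\xi$. The same integration now gives $|f^{(n)}(iy)|\lesssim1+\eps y^{-n}$.

Finally, apply Proposition~\ref{trace} along the segment from $a^\sharp$ to $a$. It gives $|f(z)-F(a^\sharp-z,b)|\lesssim\eps h^2y^{-n_0}$ for $|z-iy|\leq y/2$. Since $a^\sharp$ belongs to the smooth case, the second bound in the minimum follows.
\end{proof}

\begin{prop}\label{res}
For every local operator, $|D_b(z)|\lesssim h^2|\im z|^{-n_0}$ on bounded sets. In the situation of Lemma~\ref{model}, with $t=h/y$ and any $N$,
\begin{equation}\label{Dest}
y^n|D_b^{(n)}(iy)|\lesssim t^2\big(\eps^2h^{2s-2}+t^N\big)+y^n|f^{(n)}(iy)| .
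\end{equation}
\end{prop}
\begin{proof}
If $|\im z|\leq h$ or $h$ is not small, the first bound follows from $|D_b|\lesssim1/|\im z|$. Otherwise use Proposition~\ref{trace} and Lemma~\ref{compare} with $Y\lesssim1/|\im z|$. For \eqref{Dest}, use Lemma~\ref{compare} with $Y^2\lesssim1/y$, and Cauchy's estimate.
\end{proof}

\subsection{A Tauberian lemma}
Put
\begin{equation}\label{Edef}
\cE_\gamma(b)=\tr\big(\Op(b^2)g_\gamma(H)\big)-\int b^2g_\gamma(\sigma)\,d\zeta .
\end{equation}

\begin{lemma}\label{tauber}
For every local operator, $|\cE_\gamma(b)|\lesssim1$. If $|\sigma|\geq c$ on $B_1$, then $|\cE_\gamma(b)|\lesssim h^2$. If $\Vol(\supp b\cap\{|\sigma|\leq t\})\lesssim t$ for all $t>0$, then for $h\leq y_0\leq1$
\[
|\cE_\gamma(b)|\lesssim y_0^{1+\gamma}\big(1+|D_{b^2}(iy_0)|\big)+\int_{y_0}^1y^\gamma|D_{b^2}(iy)|\,dy .
\]
\end{lemma}
\begin{proof}
For Schwartz symbols $c$ we have $\|H\Op(c)\|_1\lesssim1$. This gives the first bound, so we may take $h$ small. It also shows that replacing $\Op(b^2)$ by $B^2$, where $B=\Op(b)$, changes $\cE_\gamma$ by $O(h^2)$ and $D_{b^2}$ by $O(h^2/|\im z|)$. These errors are admissible. We are thus comparing the positive measure $\mathfrak m(I)=\tr(B\one_I(H)B)$ with the image $\mathfrak m_0$ of $b^2d\zeta$ under $\sigma$.

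Let $\Pi=\one_{\{|t|>C_1\}}(H)$, where $C_1\geq2\|H_0\|+\sup_{B_1}|\sigma|$. By \eqref{VJ}, $HJ-JH_0=O(h)$. Hence $\|H\Pi J\|\leq\frac12\|H\Pi J\|+Ch$, and so $\int_{|t|>C_1}t^2d\mathfrak m=\|H\Pi B\|_2^2\lesssim h^2$. Together with Proposition~\ref{res} this gives
\begin{equation}\label{smooth}
\int f\,d(\mathfrak m-\mathfrak m_0)=O(h^2)\qquad\text{for smooth $f$ with }|f(t)|\lesssim1+|t|.
\end{equation}
If $|\sigma|\geq c$ on $B_1$, then \eqref{smooth} gives $\mathfrak m([-c/2,c/2])\lesssim h^2$. The second bound follows, since $g_\gamma$ is smooth outside this interval.

For the third bound, define
\[
G(t)=\frac1\pi\re\int_0^1\frac{(-iy)^\gamma}{iy-t}\,dy\quad(t\neq0),\qquad G(0)=G(0-).
\]
Cauchy's formula for $(-z)^\gamma$ on the left half of the unit disc shows that $g_\gamma-G$ is smooth on $\R$. By \eqref{smooth} we may replace $g_\gamma$ by $G$. Now
\[
G(t)=y_0^\gamma G(t/y_0)+\frac1\pi\re\int_{y_0}^1\frac{(-iy)^\gamma}{iy-t}\,dy,\qquad\Big|G(t)-\frac{c_\gamma t}{1+t^2}\Big|\lesssim\frac1{1+t^2},
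\]
for a constant $c_\gamma$. Integrate against $\mathfrak m-\mathfrak m_0$, and use that $(t+i)/(1+t^2)=1/(t-i)$. The term $y_0^\gamma G(t/y_0)$ contributes at most a constant times
\[
y_0^{1+\gamma}\Big(\Big|\int\frac{d(\mathfrak m-\mathfrak m_0)}{t-iy_0}\Big|+\im\int\frac{d\mathfrak m_0}{t-iy_0}\Big).
\]
The last integral is bounded by hypothesis.
\end{proof}

\section{Weyl law and Riesz means for rough operators}
\begin{definition}
Let $U\subset\R^{2d}$ be open. A \emph{rough operator on $U$} of regularity $s\in[1,2]$ is a self-adjoint operator $H=\Op_\hbar(\sigma)+E$, where $\sigma$ is real, $|\partial_p^\alpha\sigma|_s\lesssim1$ for all $\alpha$, and
\[
\|E\|\lesssim1,\qquad\|E\Op_\hbar(j)\|\lesssim\hbar^s,\qquad\|\Op_\hbar(j)E\Op_\hbar(j)\|\lesssim\hbar^{2s}\qquad(j\in C_0^\infty(U)).
\]
\end{definition}
The symbol may depend on $\hbar$. Throughout this section $H$ is such an operator, $b\in C_0^\infty(U)$ is real and $\cN\subset U$ is a compact neighbourhood of $\supp b$. We define $D_b$ and $\cE_\gamma(b)$ as before, with $h=\hbar$.

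\begin{lemma}\label{scale}
Let $\zeta_0\in\cN$, let $\ell,r$ be small and let $h=\hbar/(\ell r)$ be bounded. Suppose that for some $M$
\[
r^{M+1}\lesssim\ell,\qquad r^{|\alpha|}|\partial_p^\alpha\sigma(\zeta_0)|\lesssim\ell\quad(|\alpha|\leq M).
\]
Put $\Phi(x,p)=\zeta_0+(\ell x,rp)$. Then $H/\ell$ is unitarily equivalent to a local operator with parameter $h$, symbol $\tilde\sigma=\ell^{-1}\sigma\circ\Phi$, smooth part $\sigma^\sharp=\tilde\sigma*\phi$ and $\eps=\ell^{s-1}$.
\end{lemma}
\begin{proof}
A translation and a dilation take $\Op_\hbar(c)$ to $\Op_h(c\circ\Phi)$. Taylor's formula gives $|\partial_p^\alpha\tilde\sigma(0,p)|\lesssim\langle p\rangle^{M+1}$, and $\nabla_x\partial_p^\alpha\tilde\sigma$ is bounded. For $f\in\cC^s$ and $f_\ell=\ell^{-1}f(x_0+\ell\,\cdot)$ we have $\|f_\ell-f_\ell*\phi\|_{\cC^s}\lesssim\ell^{s-1}\|f\|_{\cC^s}$, because $\phi$ is even. This proves (i) of Definition~\ref{local}.

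Take a real $j_*\in C_0^\infty(U)$ equal to $1$ near $\cN$. Put $J_*=\Op_\hbar(j_*)$ and $k=\ell^{-1}(1-j_*)\circ\Phi$. The symbol $k$ vanishes for $|\zeta|\leq c/\max(\ell,r)$. So it vanishes on $B_4$ and satisfies $|\partial^\alpha k|\lesssim\langle\zeta\rangle^{M+1}$. In the new variables,
\[
\ell^{-1}E=\ell^{-1}EJ_*+E\Op(k)=\ell^{-1}J_*EJ_*+\Op(k)EJ_*+E\Op(k).
\]
Since $\hbar^s/\ell\leq\eps h^s$, property (ii) follows.
\end{proof}
We refer to $\Phi(B_5)$ as a \emph{box}, and give it the type of this local operator.

\subsection{Lipschitz symbols}
\begin{thm}\label{rough1}
Let $s=1$ and $\eta_\sigma=\hbar/(|\nabla_p\sigma|+\hbar^{1/3})$. Then
\[
|\cE_\gamma(b)|\lesssim\int_{\cN}\eta_\sigma^2\,(|\sigma|+\eta_\sigma)^{\gamma-2}\,d\zeta .
\]
If $s>1$ and $|\sigma|+|\nabla_p\sigma|\geq c$ on $\cN$, then $|\cE_1(b)|\lesssim\hbar^2$.
\end{thm}
\begin{proof}
Apply Proposition~\ref{part} to $r=|\sigma|^{1/2}+|\nabla_p\sigma|+\hbar^{1/3}$ and $\ell=r^2$. These functions vary slowly, by Taylor's formula. For small $c_*$ the boxes that meet $\supp b$ lie in $\cN$, and Lemma~\ref{scale} applies with $M=1$. We claim that in each box the rescaled error for $b\chi_k$ satisfies
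\begin{equation}\label{boxclaim}
|\tilde\cE_\gamma|\lesssim h^2\int_{B_5}(|\tilde\sigma|+h)^{\gamma-2}\,d\zeta .
\end{equation}
If $h$ is not small, or if $|\tilde\sigma|\geq1/8$ on $B_1$, this follows from the first two parts of Lemma~\ref{tauber}.

Otherwise $|\nabla_p\sigma|\geq r/3$ at the centre, so $\partial_e\tilde\sigma\geq1/4$ on $B_5$ for a $p$-direction $e$. Then $\tilde\sigma$ has a zero in $B_{3/2}$, and hence on all nearby lines parallel to $e$. So the integral in \eqref{boxclaim} is at least $c\int_h^1y^{\gamma-2}dy$. Lemma~\ref{model} and \eqref{Dest} give $|\tilde D(iy)|\lesssim h^2/y^2$. Lemma~\ref{tauber} with $y_0=2h$ now proves \eqref{boxclaim}.

In the original variables the error is $(\ell_kr_k)^d\ell_k^\gamma\tilde\cE_\gamma$, and $\ell_kh=\hbar/r_k\lesssim\eta_\sigma$ on the box. The function $\eta^2(|\sigma|+\eta)^{\gamma-2}$ increases with $\eta$, so summation gives the first claim.

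For the second claim, use finitely many boxes of fixed size, each elliptic or $p$-monotone. By \eqref{Dest}, $|\tilde D(iy)|\lesssim h^{2s}y^{-2}+(h/y)^3+h^2$. Lemma~\ref{tauber} then gives $O(h^2)$.
\end{proof}

\subsection{Non-critical energies}
\begin{thm}\label{rough2}
Let $s=1+\mu$ with $\gamma/2<\mu\leq1$, and suppose that $|\sigma|+|\nabla\sigma|\geq c$ on a fixed neighbourhood of $\cN$. Then $|\cE_\gamma(b)|\lesssim\hbar^{1+\gamma}$.
\end{thm}

We estimate $D=D_{b^2}$ near $iy$ with a partition that depends on $y$. Let $\tau_0$ be a small constant and $\hbar/\tau_0\leq y\leq\tau_0$. Put
\begin{gather*}
T=\hbar/y,\qquad\tau=\max(T,y),\qquad\delta=\frac{2\mu-\gamma}4,\qquad\vartheta=\frac{\delta}{n_0+3},\qquad L=\tau^{-\vartheta},\\
\lambda=\max(yL,T^{4/\mu}),\qquad r_-=TL,\qquad r_+=1/L,\qquad\rho_0=\max(T,y^{1/2}).
\end{gather*}
Then $L$ is large, $\tau\leq\rho_0\leq\tau^{1/2}$ and $\hbar\leq\rho_0^3$. Fix an integer $M\geq4/(\mu\vartheta)$, so that $r_+^M\leq\lambda$. Define
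\[
u(\zeta,\rho)=\lambda+|\sigma|+\rho|\nabla_p\sigma|,\qquad v(\zeta,\rho)=\sum_{2\leq|\alpha|\leq M}\rho^{|\alpha|}|\partial_p^\alpha\sigma| .
\]
The quotient $v/(\rho u)$ is non-decreasing in $\rho$. Let $r(\zeta)$ be the largest $\rho\in[r_-,r_+]$ with $v\leq u$, or $r_-$ if there is none. Put $\ell(\zeta)=(u+v)(\zeta,r(\zeta))$. Since $v\lesssim\rho^2$, we have $r\gtrsim\min(r_+,\lambda^{1/2})$, and therefore $r\gtrsim\rho_0$.

Suppose that $|x'-x|\leq c\ell$ and $|p'-p|\leq cr$. By Taylor's formula and $r^{M+1}\leq\lambda$, each quantity $r^{|\alpha|}\partial_p^\alpha\sigma$ with $|\alpha|\leq M$ changes by at most $Cc\ell$ between $\zeta$ and $\zeta'$. For small $c$, the monotonicity of $v/(\rho u)$ then gives $r/2\leq r(\zeta')\leq2r$ and $\ell(\zeta')\approx\ell$. So Proposition~\ref{part} and Lemma~\ref{scale} apply. We keep only the boxes that meet $\supp b$.

\begin{lemma}\label{count}
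Let $m_k=(\ell_kr_k)^d/\ell_k$. Then $\sum_{r_k\leq\rho}m_k\lesssim L^2\rho$ for $\rho\geq\tau$.
\end{lemma}
\begin{proof}
We have $m_k\lesssim\int_{\Phi_k(B_1)}(\lambda+|\sigma|)^{-1}d\zeta$. By the non-critical condition, the integral of this function over $\cN$ is $O(|\log\lambda|)=O(L)$. This settles the case $\rho\gtrsim r_+$. It remains to bound the integral over
\[
Z_\rho=\{\zeta\in\cN:u(\zeta,\rho)\leq v(\zeta,\rho)\},\qquad\tau\leq\rho<r_+,
\]
since this set contains the points of $\cN$ where $r\leq\rho$. The sets $Z_\rho$ increase with $\rho$, and $|\sigma|+|\nabla_p\sigma|\lesssim1/L$ on them. After a finite covering we may therefore work in a cube on which, say, $|\partial_{x_1}\sigma|\geq c$. Fix $x_2,\dots,x_d$ and let $Z'_\rho$ be the projection of this slice of $Z_\rho$ to $p$-space. The $x_1$-integral is $O(L)$, so it suffices to prove that $\Vol Z_\rho'\lesssim L\rho$.

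We claim the following. Let $\rho_1\leq r_+$ and $\rho_2=\rho_1/\kappa_1$, with $1\leq\kappa_1\leq L^{1/(2M)}$. Then for each cube $Q$ of side $\rho_1$, the set $Z'_{\rho_2}\cap Q$ can be covered by $C\kappa_1^{d-1}$ cubes of side $\rho_2$. As $\rho\geq L^{-1/\vartheta}$, a bounded number of such steps leads from $r_+$ to $\rho$. This gives $\Vol Z'_\rho\lesssim\rho/r_+$, as required.

To prove the claim, pick $\zeta^0=(x^0,p^0)$ in the slice of $Z_{\rho_2}$ with $p^0\in Q$. Put $v_1=v(\zeta^0,\rho_1)\geq\lambda$. Let $P$ be the Taylor polynomial of degree $M$ of $\sigma(x^0,\cdot)$ at $p^0$, and let $v_P$ be the function $v$ formed with $P$. For any other point $\zeta=(x,p)$ of this slice with $p\in Q$,
\[
c|x-x^0|\leq|\sigma(x^0,p)|+v(\zeta,\rho_1)\leq Cv_1+C\rho_1^2|x-x^0| .
\]
Hence $|x-x^0|\lesssim v_1$, and for $1\leq|\alpha|\leq M$
\[
\rho_2^{|\alpha|}|\partial_p^\alpha\sigma(\zeta)-\partial^\alpha P(p)|\lesssim\rho_1v_1+\rho_1^{M+1}\lesssim v_1/L .
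\]
On the other hand, $v_P(\cdot,\rho_2)\gtrsim\kappa_1^{-M}v_1\geq L^{-1/2}v_1$ within distance $C\rho_1$ of $Q$. This follows from the equivalence of norms on polynomials modulo affine functions. Therefore $\rho_2|\nabla P(p)|\leq2v_P(p,\rho_2)$. By Taylor's formula, $\rho_2|\nabla P|\lesssim v_P(\cdot,\rho_2)$ on the $\sqrt d\rho_2$-neighbourhood of $Z'_{\rho_2}\cap Q$.

At every point of this neighbourhood, some $f=\partial^\alpha P$ with $1\leq|\alpha|<M$ satisfies $|f|<C'\rho_2|\partial_jf|$ for some $j$. Otherwise we would have $0<v_P\leq C\rho_2|\nabla P|/C'$, which is impossible for large $C'$. On a line in the direction $e_j$, this inequality holds only within distance $MC'\rho_2$ of a complex zero of $f$. So the neighbourhood has volume $O(\rho_2\rho_1^{d-1})$, which proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rough2}]
By a finite partition we may assume that $\supp b$ lies in $\Phi(B_1)$ for one box of fixed size. Then Proposition~\ref{res} and Lemma~\ref{tauber} apply to $D$.

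Write $D=\sum_kD_{b^2\chi_k^2}$, and let $\tilde D_k$ be the corresponding rescaled functions. Fix $n=N\geq4/\vartheta$, so that $L^{-n}\leq\tau^4\leq\rho_0^{2\mu}$. In the $k$-th box put
\[
\tilde y=y/\ell_k\lesssim1/L,\qquad t=h/\tilde y=T/r_k\lesssim1/L,\qquad X_k=\tilde y^n|\tilde D_k^{(n)}(i\tilde y)| .
\]
Then $y^n|D^{(n)}(iy)|\leq\sum m_kX_k$. We claim that
\begin{equation}\label{Xk}
X_k\lesssim L^{n_0+1}t^2\rho_0^{2\mu}.
\end{equation}
The first term of \eqref{Dest} obeys this bound, because $\eps h^{\mu}=(\hbar/r_k)^\mu\lesssim\rho_0^{2\mu}$. It remains to identify the type of the box and to apply Lemma~\ref{model}. Below, $u,v,r,\ell$ are evaluated at the centre.

If $|\sigma|+r|\nabla_p\sigma|\geq\ell/4$, the box is elliptic or $p$-monotone. The model term is then $h^2\tilde y^n\lesssim t^2L^{-n}$.

Otherwise, either $v\leq u$ and $\ell\leq4\lambda$, or $v>u$, $r=r_-$ and $\ell\lesssim r_-^2$. In both cases $|\sigma|+|\nabla_p\sigma|\leq\ell+\ell/r$ is small, so the box is $x$-monotone. There are three possibilities.
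\begin{itemize}
\item $\ell\leq4yL$. Then $\tilde y\gtrsim1/L$ and $\eps\lesssim L\rho_0^{2\mu}$. So $h^2(\tilde y^n+\eps\tilde y^{-n_0})$ obeys \eqref{Xk}.
\item $\ell\leq4\lambda$ and $\lambda=T^{4/\mu}$. Then $\tau=T$ and $\tilde y^n+\eps\lesssim T^4\lesssim t^2\rho_0^{2\mu}$.
\item $r=r_-$ and $\ell\lesssim r_-^2$. Then $t\gtrsim1/L$ and $\tilde y^n+\eps\lesssim L^2\rho_0^{2\mu}\lesssim L^4t^2\rho_0^{2\mu}$.
\end{itemize}
This proves \eqref{Xk}. Since $r_k\gtrsim\rho_0$, Lemma~\ref{count} and a dyadic summation give $\sum m_kr_k^{-2}\lesssim L^2/\rho_0$. Therefore
\[
y^n|D^{(n)}(iy)|\lesssim L^{n_0+3}\,T^2\rho_0^{2\mu-1}=\tau^{-\delta}\,T^{1+\gamma}(T/\rho_0)^{1-\gamma}\rho_0^{2\mu-\gamma}\leq T^{1+\gamma}\tau^\delta .
\]
At $y=\tau_0$ all derivatives of $D$ are $O(\hbar^2)$. Both $T^{1+\gamma+\delta}$ and $T^{1+\gamma}y^\delta$ are negative powers of $y$. So $n$ integrations give
\[
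|D(iy)|\lesssim\hbar^2+(\hbar/y)^{1+\gamma}\big((\hbar/y)^\delta+y^\delta\big).
\]
Lemma~\ref{tauber}, with $y_0$ a large fixed multiple of $\hbar$, completes the proof.
\end{proof}

\section{Proof of main theorems}
We write $A=A(\hbar)$ and $\Op=\Op_\hbar$, and suppose that Assumption~\ref{as1} holds. By density, $\cD$ contains the $H^m$ functions with compact support in $\Omega$, and \eqref{form} holds when one argument is such a function.

\begin{lemma}\label{reduce}
Let $U=\Omega_0\times\{|p|<R\}$ with $\Omega_0\Subset\Omega$ open. For large $C_1$, the operator $H=\min(A,C_1)$ is a rough operator on $U$ of regularity $s$. On $U$ its symbol satisfies $\partial_p^\alpha(\sigma-a_0)=O(\hbar)$ and
\begin{equation}\label{sigma}
\sigma=a_0+\hbar a_1+\hbar^2\operatorname{div}_xW,\qquad|W|+\hbar|\nabla_xW|\lesssim1 .
\end{equation}
If $s>1$, then also $\nabla_x(\sigma-a_0)=O(\hbar^{s-1})$ on $U$.
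\end{lemma}
\begin{proof}
Take real $\varphi\prec\varphi_1$ in $C_0^\infty(\Omega)$ with $\varphi=1$ on $\Omega_0$. Take a real $\chi\in C_0^\infty(\R^d)$ with $\chi(p)=1$ for $|p|\leq R$. Put $c_{\alpha\beta}=\varphi_1a_{\alpha\beta}$, $f_\alpha=p^\alpha\chi$ and
\[
A_c=\sum(\hbar D)^\alpha c_{\alpha\beta}(\hbar D)^\beta,\qquad\tilde A=\chi(\hbar D)A_c\chi(\hbar D).
\]
Writing $f_\alpha=\int\hat f_\alpha(u)e^{iu\cdot p}du$, we find that $\tilde A=\Op(\sigma)$ with
\[
\sigma=\sum\iint\hat f_\alpha(u)\hat f_\beta(u')\,c_{\alpha\beta}\big(x+\tfrac\hbar2(u-u')\big)e^{i(u+u')\cdot p}\,du\,du'.
\]
The statements about $\sigma$ follow from this formula and the identity
\[
c(x+y)=c(x)+y\cdot\nabla c(x)+\operatorname{div}_x\Big(y\int_0^1\big(c(x+ty)-c(x)\big)dt\Big).
\]

Let $j\in C_0^\infty(U)$ be real, and put $J=\Op(j)$ and $J^\circ=\varphi J$. Then $J^\circ=J+O(\hbar^\infty)$ as a map from $L^2$ to $H^m_\hbar$. By Lemma~\ref{calc}(ii), $A_cJ^\circ-\tilde AJ=O(\hbar^s)$ from $L^2$ to $H_\hbar^{-m}$, and $(1-\varphi_1)\tilde AJ=O(\hbar^s)$ on $L^2$. In the dual of $\cD$ we have $AJ^\circ=\varphi_1A_cJ^\circ$. So Assumption~\ref{as1}(i) gives
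\begin{equation}\label{AJ}
\Lambda^{-1}(AJ^\circ-\tilde AJ)=O(\hbar^s),\qquad J^{\circ*}AJ^\circ=J\tilde AJ+O(\hbar^\infty).
\end{equation}
Let $C_1\geq1+2\|\tilde A\|$ and $\Pi=\one_{(C_1,\infty)}(A)$, and put $X(j)=\|\Pi\Lambda J^\circ\|\lesssim1$. By \eqref{AJ}, $\Pi\Lambda J^\circ=\Lambda A^{-1}\Pi\tilde AJ+O(\hbar^s)$. If $j\prec j_+\in C_0^\infty(U)$, Lemma~\ref{calc} gives
\[
\tilde AJ=J^\circ\tilde A+J_+^\circ[\tilde A,J]+O(\hbar^s),\qquad[\tilde A,J]=O(\hbar).
\]
Hence $X(j)\leq\frac12X(j)+C\hbar X(j_+)+C\hbar^s$. Two iterations give $X(j)\lesssim\hbar^s$, and then $\Pi\tilde AJ=O(\hbar^s)$. Therefore
\[
HJ^\circ=(1-\Pi)AJ^\circ+C_1\Pi J^\circ=\tilde AJ+O(\hbar^s).
\]
Also $0\leq A-H\leq\Pi\Lambda^2$, so $J^{\circ*}(A-H)J^\circ=O(\hbar^{2s})$. Thus $E=H-\tilde A$ has the required properties for real $j$. A general $j$ is handled by inserting a real $j_+\succ j$.
\end{proof}

\begin{lemma}\label{far}
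If Assumption~\ref{as2} holds, then $\Tr g_0(A)=O(\hbar^{-d})$. In that case $\cR_\gamma(1)=\cR_\gamma(\psi)+O(\hbar^{2-d})$ for every real $\psi\in C_0^\infty(\Omega)$ equal to $1$ near $\cK$.

If $\Tr g_0(A)=O(\hbar^{-d})$, $\psi\in C_0^\infty(\Omega)$, and $\chi_0\in C_0^\infty(\R^d)$ equals $1$ on a large enough ball, then $b=\psi(x)\chi_0(p)$ satisfies
\[
\Tr[\psi g_\gamma(A)\psi]=\Tr[\Op(b^2)g_\gamma(A)]+O(\hbar^{2-d}).
\]
\end{lemma}
\begin{proof}
Let $\varphi\prec\varphi_1$ be real functions in $C_0^\infty(\Omega)$, and let $\chi_1\in C_0^\infty(\R^d)$ equal $1$ for $|p|\leq R$. Put $S_1=\varphi_1(1-\chi_1(\hbar D))\varphi$. Under Assumption~\ref{as2}, and if $\varphi=1$ on $\cK$, also put $S_2=1-\varphi$. For $S=S_1$ or $S_2$ and $u,v\in\cD$ we have
\begin{align*}
|\cA_\hbar[Su,v]-\cA_\hbar[u,S^*v]|&\lesssim\hbar\|\Lambda u\|\|\Lambda v\|,\\
\cA_\hbar[Su,Su]&\geq c\|\Lambda Su\|^2-C\hbar^2\|u\|^2 .
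\end{align*}
The first estimate follows from Leibniz's rule and Lemma~\ref{calc}(i). For $S_2$ the second follows from Assumption~\ref{as2}. For $S_1$ it holds when $R$ is large, since Assumption~\ref{as1}(i) gives $\|S_1u\|\leq CR^{-m}\|\Lambda S_1u\|+O(\hbar^\infty)\|u\|$ with $C$ independent of $R$.

Let $u$ be a unit vector in the range of $\one_{[E_0-\hbar,E_0]}(A)$, where $E_0\leq0$. Then $\re\cA_\hbar[u,S^*Su]\leq C\hbar\|Su\|$. Taking $v=Su$ above, we get $\|Su\|\lesssim\hbar$.

The operator $1-S_1-S_2=\varphi_1\chi_1(\hbar D)\varphi$ has Hilbert--Schmidt norm $O(\hbar^{-d/2})$, and it maps each such $u$ to a vector of norm at least $1/2$. So under Assumption~\ref{as2} the non-positive spectrum consists of $O(\hbar^{-d})$ eigenvalues.

Finally, $1-\psi^2=S_2(1-\psi^2)S_2$ if $\varphi\prec\psi$. Similarly, $\psi^2-\Op(b^2)=S_1^*(\psi^2-\Op(b^2))S_1+O(\hbar^\infty)$ if $\psi\prec\varphi$ and $\chi_1\prec\chi_0$. So each eigenfunction contributes $O(\hbar^2)$ to the two differences of traces.
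\end{proof}

\subsection{Proof of Theorems~\ref{main1} and~\ref{main2} and their corollaries}
\begin{proof}[Proof of Theorems~\ref{main1} and~\ref{main2}]
By Lemma~\ref{far} we may take $\psi\in C_0^\infty(\Omega)$ and replace $\psi^2$ by $\Op(b^2)$. We choose $\chi_0=1$ wherever $a_0\leq1$ and $x\in\supp\psi$. Apply Lemma~\ref{reduce} with $U\supset\supp b$, and note that $g_\gamma(H)=g_\gamma(A)$.

We next compare the phase space integrals. Let $k(t)=g_\gamma'(t)\beta(t/\hbar)$, where $\beta$ is smooth, vanishes for $t\geq-1$ and equals $1$ for $t\leq-2$. Put $\mathfrak w(t)=(|t|+\hbar)^{\gamma-2}$ if $\gamma<1$, and $\mathfrak w(t)=\hbar^{-1}\one_{\{|t|\leq C\hbar\}}$ if $\gamma=1$. Since $\sigma-a_0=O(\hbar)$,
\[
|g_\gamma(\sigma)-g_\gamma(a_0)-k(a_0)(\sigma-a_0)|\lesssim\hbar^2\mathfrak w(a_0),\qquad|k|+|k'|\lesssim1+\mathfrak w .
\]
Insert \eqref{sigma} and integrate the divergence by parts. This gives
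\begin{equation}\label{final}
|\cR_\gamma(\psi)|\lesssim\hbar^{-d}\Big(|\cE_\gamma(b)|+\hbar^2+\hbar^2\int_{\supp b}\mathfrak w(a_0)\,d\zeta\Big).
\end{equation}
Under \eqref{nc} we have $\Vol(\supp b\cap\{|a_0|\leq t\})\lesssim t$, so the last term in the bracket is $O(\hbar^{1+\gamma})$. Moreover $\sigma\to a_0$ in $C^1(U)$, so Theorem~\ref{rough2} applies. This proves Theorem~\ref{main1}.

For Theorem~\ref{main2} we use Theorem~\ref{rough1}. We have $\hbar\lesssim\eta\approx\eta_\sigma$ and $|\sigma|+\eta\approx|a_0|+\eta$. The region where $|a_0|\geq c$ contributes $O(\hbar^2)$, because there $\eta_\sigma$ may be replaced by $\hbar/r_k\approx\hbar$ in the summation of \eqref{boxclaim}. The last term of \eqref{final} is dominated by the stated bound as well.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1}]
For small $\cN$ we have $\eta\approx\hbar$ on $\cN$ and $\Vol(\cN\cap\{|a_0|\leq t\})\lesssim t$. This gives (a) for $\gamma<1$. For $\gamma=1$, use \eqref{final} and the second part of Theorem~\ref{rough1}.

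For (b), let $\hbar=1/\lambda$ and fix a smooth positive density on the manifold. In the corresponding $L^2$ space, let $A$ be the operator of the form $\int(\hbar^2|\nabla u|^2_{\mathsf g}-\varrho|u|^2)\,d{\rm vol}_{\mathsf g}$ on $H^1$. By the variational principle the counting function equals $\Tr g_0(A)$. It is $O(\hbar^{-d})$ by comparison with a smooth metric.

Take a small chart $\Omega$ in which the density is Lebesgue measure, and identify $L^2$ of its complement unitarily with $L^2(\R^d\setminus\Omega)$. Then Assumption~\ref{as1} holds with $a_0=\sqrt{\det\mathsf g}\,(|p|_{\mathsf g}^2-\varrho)$, which satisfies \eqref{ncp}. Now sum (a) over a partition $\sum\psi_i^2=1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor2}]
For fixed $x$, write $a_0=Q(q)+V_0$, where $q$ is a translate of $p$ and $Q$ is a positive definite quadratic form. Then $|\nabla_pa_0|\approx|q|$. The ball $|q|\leq\hbar^{1/3}$ contributes $O(\hbar^{(d+2\gamma)/3})$ to the $p$-integral in Theorem~\ref{main2}.

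Consider a dyadic shell $|q|\approx R$ with $\hbar^{1/3}\leq R\lesssim1$. For all but boundedly many shells, $|a_0|\gtrsim R^2$ and the contribution is $O(\hbar^2R^{d-6+2\gamma})$. Each remaining shell contributes at most a constant times
\[
\hbar^2R^{d-4}\int_0^{CR^2}(t+\hbar/R)^{\gamma-2}dt\lesssim
\begin{cases}\hbar^{1+\gamma}R^{d-3-\gamma},&\gamma<1,\\ \hbar^2R^{d-4}\log(2R^3/\hbar),&\gamma=1.\end{cases}
\]
Summing these bounds proves the corollary.
\end{proof}

\subsection{Proof of Theorems~\ref{sharp1} and~\ref{sharp2}}
In this section $a_1=0$, and $\cR(V)$ denotes the remainder $\cR_\gamma(1)$ for the potential $V$.

We use the following Baire argument. Let $\mathcal X$ be the closure of a space of smooth functions in a H\"older-type norm. Suppose that $\cR(V_0+v)=O(\hbar^{1+\gamma-d})$ for all $v$ in a closed ball of $\mathcal X$. Let $F_n$ be the set of $v$ in this ball with $|\cR(V_0+v)|\leq n\hbar^{1+\gamma-d}$ for all $\hbar\leq1/n$. For $\gamma>0$ these sets are closed. For $\gamma=0$ and $d=1$ the closure of $F_n$ lies in $F_{n+2}$, since eigenvalues have multiplicity at most two. So there are a smooth potential $V$ and constants $C,\delta>0$ such that, for small $\hbar$,
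\begin{equation}\label{baire}
|\cR(V+w)-\cR(V)|\leq C\hbar^{1+\gamma-d}\qquad\text{whenever }\|w\|_{\mathcal X}\leq\delta .
\end{equation}
It suffices to contradict \eqref{baire} with some $w$ depending on $\hbar$.

\begin{proof}[Proof of Theorem~\ref{sharp1}(a)]
Let $V_0=|x|^2-\frac12$, and let $\mathcal X$ be the closure of $C_0^\infty(\{|x|<2\})$ in $\cC^{1+\mu}$. For small $v$ we have $V>-1$ and $\nabla V\neq0$ on $\{V=0\}$, so \eqref{nc} holds.

Let $\ell=\hbar^{2/3}$ and $0\neq\beta\in C_0^\infty((1,2))$ real. Put $w=-c\,\ell^{1+\mu}\beta(V/\ell)^2$, with $c$ so small that $\|w\|_{\mathcal X}\leq\delta$. Since $V+w>0$ on $\supp w$, the phase space integral is unchanged. Choose $0\neq f\in C_0^\infty((-2,-1))$ with $0\leq f\leq-g_\gamma'$. Then $g_\gamma(t)-\ell^\gamma\int_{t/\ell}^\infty f$ is non-increasing, and $w\leq0$. The min-max principle and first order perturbation theory give
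\[
\cR(V+w)-\cR(V)\geq c\,\ell^{\gamma+\mu}\int_0^1\Tr\big[\beta(V/\ell)f((A+tw)/\ell)\beta(V/\ell)\big]\,dt .
\]
We show that the trace is at least $c'\hbar^{1-d}$. This contradicts \eqref{baire}, because $2(\gamma+\mu)/3<\gamma$.

Write the trace as $(2\pi\hbar)^{-d}$ times the integral of the non-negative expectation values in Gaussian coherent states of spatial width $\ell$, centred at $(x,p)$. Restrict the integral to the set
\[
|V(x)|\leq\ell,\qquad\big||p|-1\big|\leq\hbar^{1/3},\qquad p\cdot\nabla V(x)\geq|\nabla V(x)|/2,
\]
which has volume $\gtrsim\hbar$. It suffices to show that the integrand is bounded below on this set.

Take any sequence of such points and values of $t$, with $\hbar\to0$. Translate $(x,p)$ to the origin and dilate by $\ell$. Along a subsequence, $(A+tw)/\ell$ converges on Schwartz functions to
\[
A_\infty=(q_0+2p_0\cdot D_X)^2+v_0+\omega_0\cdot X,\qquad p_0\cdot\omega_0>0 .
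\]
This operator is essentially self-adjoint on Schwartz functions, so we have strong resolvent convergence. The integrand therefore tends to $\langle f(A_\infty)u,u\rangle$, where $u$ is $\beta(v_0+\omega_0\cdot X)$ times a Gaussian. On each line parallel to $p_0$, $A_\infty$ is an Airy operator and $u$ has compact support. The Airy transform of such a function is entire, so the limit is positive.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{sharp1}(b) and~\ref{sharp2}(a)]
In the first case take $V_0=x^2-1$, and let $\mathcal X$ be the closure of $C_0^\infty((-2,2))$ in $C^1$. In the second case take $V=-\varrho$ and $V_0=-1$ on the circle, and let $\mathcal X$ be the closure of the smooth functions in the norm defined by $\omega$. Let $I$ be a compact interval on which $V=-k_0^2<0$, and let $\beta\geq0$ be smooth and supported in its interior. We define $k$ and the Pr\"ufer angle $\theta$ together by
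\[
k=k_0\exp\big(-\hbar\beta k_0^{-1}\cos2\theta\big),\qquad\theta'=\frac k\hbar+\frac{k'}{2k}\sin2\theta,\qquad\theta(\min I)=0 .
\]
For small $\hbar$ this can be solved for $\theta'$ and is a regular equation. It gives
\[
\hbar\theta'=k_0+O(\hbar),\qquad k'/k=k_0'/k_0+2\beta\sin2\theta+O(\hbar).
\]
So $w=k_0^2-k^2$ is supported in $\supp\beta$, and satisfies $w=O(\hbar)$ and $|w'|\leq4k_0^2\beta+O(\hbar)$.

The Dirichlet operator $-\hbar^2\partial_x^2-k^2$ on $I$ has $\lfloor\theta(\max I)/\pi\rfloor$ non-positive eigenvalues. Integrating the oscillating terms by parts, we find
\[
\theta(\max I)=\hbar^{-1}\int_Ik+\frac12\int_I\beta+O(\hbar).
\]
Dirichlet conditions at the ends of $I$ change a counting function by at most two. Comparing with the case $\beta=0$, we obtain $\cR(V+w)-\cR(V)\geq\frac1{2\pi}\int\beta-5$ for small $\hbar$.

In the first case $\int dx/|V|$ diverges at the turning points. So $\int\beta$ can be made arbitrarily large while $4k_0^2\beta\leq\delta/2$. In the second case $\|w\|_{\mathcal X}\lesssim\hbar/\omega(\hbar)\to0$ for every fixed $\beta$. In both cases \eqref{baire} fails.
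\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp2}(b) and (c)]
For (c) take $\omega(t)=t$. Let $V_0\geq0$ be smooth, zero on the unit cube and $1$ near infinity. Choose disjoint closed cubes $Q_j$ in the unit cube and a function $0\leq\phi_0\in C_0^\infty((0,1)^d)$, $\phi_0\neq0$.

Suppose that $V_{j-1}$ has been defined and vanishes on $Q_j$. Divide $Q_j$ into cubes $x_i+[0,\ell]^d$. Choose $\hbar_j^2\approx\ell^2\omega(\ell)$ so that $0$ is not an eigenvalue of $-\hbar_j^2\Delta+V_{j-1}$; this excludes only countably many values. Put
\[
\Theta=1+\sum_i\phi_0((x-x_i)/\ell),\qquad w=\hbar_j^2\,\Delta\Theta/\Theta .
\]
Then $|w|+\ell|\nabla w|\lesssim\omega(\ell)$, so $w$ has modulus of continuity $O(\omega)$, uniformly in $j$. The form of $-\hbar_j^2\Delta+V_{j-1}+w$ at $\Theta u$ equals
\[
\int\big(\hbar_j^2\Theta^2|\nabla u|^2+V_{j-1}|u|^2\big)\,dx ,
\]
and $\Theta\geq1$. By the min-max principle, adding $w$ does not increase $\Tr g_\gamma$. But $w$ takes negative values, so the Weyl term increases by
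\[
\Xi_j\approx\Vol(Q_j)\,\ell^{-d}\omega(\ell)^\gamma .
\]
Consequently, at $\hbar=\hbar_j$, either $\cR(V_{j-1})\geq\Xi_j/2$ or $\cR(V_{j-1}+w)\leq-\Xi_j/2$. Let $V_j$ be $V_{j-1}$ in the first case and $V_{j-1}+w$ otherwise.

With $\Xi_j/4$ in place of $\Xi_j/2$, either inequality survives sufficiently small uniform perturbations on the unit cube. For $\gamma=0$ this uses the choice of $\hbar_j$ in the first case and upper semicontinuity of the counting function in the second. So if $\ell$ decreases fast enough with $j$, the limit $V$ has modulus of continuity $O(\omega)$ and $|\cR(V)|\geq\Xi_j/4$ at $\hbar=\hbar_j$.

For $d=3$ and $\gamma=0$ we have $\Xi_j\approx\Vol(Q_j)\hbar_j^{-2}\omega(\ell)/\ell$. For $\omega(t)=t$ we have $\Xi_j\approx\Vol(Q_j)\hbar_j^{(d+2\gamma)/3-d}$. Taking $\ell$ small enough at each step proves (b) and (c).
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABG} W.~O. Amrein, A. Boutet de Monvel and V. Georgescu, \emph{$C_0$-groups, commutator methods and spectral theory of $N$-body Hamiltonians}, Birkh\"auser, 1996.
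\bibitem{BI} M. Bronstein and V. Ivrii, Sharp spectral asymptotics for operators with irregular coefficients. I. Pushing the limits, \emph{Comm. Partial Differential Equations} 28 (2003).
\bibitem{DS} M. Dimassi and J. Sj\"ostrand, \emph{Spectral asymptotics in the semi-classical limit}, Cambridge University Press, 1999.
\bibitem{FP} C. Fefferman and D.~H. Phong, On positivity of pseudo-differential operators, \emph{Proc. Nat. Acad. Sci. USA} 75 (1978).
\bibitem{HR1} B. Helffer and D. Robert, Calcul fonctionnel par la transformation de Mellin et op\'erateurs admissibles, \emph{J. Funct. Anal.} 53 (1983).
\bibitem{HR2} B. Helffer and D. Robert, Riesz means of bound states and semiclassical limit connected with a Lieb--Thirring's conjecture, \emph{Asymptotic Anal.} 3 (1990).
\bibitem{Ho} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, Springer, 1983.
\bibitem{Iv1} V. Ivrii, Sharp spectral asymptotics for operators with irregular coefficients, \emph{Internat. Math. Res. Notices} (2000).
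\bibitem{Iv2} V. Ivrii, Sharp spectral asymptotics for operators with irregular coefficients. II. Domains with boundaries and degenerations, \emph{Comm. Partial Differential Equations} 28 (2003).
\bibitem{Iv3} V. Ivrii, \emph{Microlocal analysis, sharp spectral asymptotics and applications I}, Springer, 2019.
\bibitem{Mi1} S. Mikkelsen, Optimal semiclassical spectral asymptotics for differential operators with non-smooth coefficients, arXiv:2209.06371; \emph{J. Pseudo-Differ. Oper. Appl.} 15 (2024). We refer to the 2022 arXiv text.
\bibitem{Mi2} S. Mikkelsen, Sharp semiclassical spectral asymptotics for Schr\"odinger operators with non-smooth potentials, \emph{J. Spectr. Theory} 15 (2025), 819--846; arXiv:2309.12015.
\bibitem{Mo} E. Mourre, Absence of singular continuous spectrum for certain self-adjoint operators, \emph{Comm. Math. Phys.} 78 (1981).
\bibitem{Pl} {\AA}. Pleijel, On a theorem by P. Malliavin, \emph{Israel J. Math.} 1 (1963).
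\bibitem{Ro} A. Royer, Wigner function as the expectation value of a parity operator, \emph{Phys. Rev. A} 15 (1977).
\bibitem{Sm} H.~F. Smith, Sharp $L^2\to L^q$ bounds on spectral projectors for low regularity metrics, \emph{Math. Res. Lett.} 13 (2006).
\bibitem{Yo} Y. Yomdin, The geometry of critical and near-critical values of differentiable mappings, \emph{Math. Ann.} 264 (1983).
\bibitem{Zi2} L. Zielinski, Sharp spectral asymptotics and Weyl formula for elliptic operators with non-smooth coefficients, Part 2, \emph{Colloq. Math.} 92 (2002), 1--18.
\bibitem{Zi3} L. Zielinski, Sharp semiclassical estimates for the number of eigenvalues below a degenerate critical level, \emph{Asymptot. Anal.} 53 (2007), 97--123.
\bibitem{Zw} M. Zworski, \emph{Semiclassical analysis}, American Mathematical Society, 2012.
\end{thebibliography}

\end{document}
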